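\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\tK}{\widetilde{\mathcal{K}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
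\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\Md}{\mathsf{M}_d}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Bunb}{\overline{\mathrm{Bun}}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Quot}{\mathsf{Quot}}
\newcommand{\vir}{\mathrm{vir}}

\begin{document}

\title[Borel--Weil--Bott for maps from curves]{A Borel--Weil--Bott theorem for maps from curves to flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute all cohomology groups of tautological line bundles on the compactified space of maps of large degree from a smooth projective curve of any genus to a flag variety $G/P$. The groups are built from Weyl modules of the current algebra, spread out over linear systems on the curve. The underlying theorem determines the direct images under the Abel--Jacobi map in an explicit range of degrees. As an application, we find the cohomology on the Quot scheme of bundles corresponding to a basis of the representation ring of $\mathrm{GL}_r$. In large degree, this lifts the $K$-theoretic Vafa--Intriligator numbers of Sinha and Zhang to vector spaces.
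\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g$, and let $X=G/P$ be a flag variety. Euler characteristics on compactifications of the space of maps from $C$ to $X$ are the basic invariants of quantum $K$-theory with fixed domain. For Grassmannians, Sinha and Zhang~\cite{SZ} computed them on the Quot scheme by a formula of Vafa--Intriligator type. In \cite[\S1.5]{SZ} they propose to pass to other targets, and from Euler characteristics to cohomology groups. For constant maps from $\bP^1$, both steps are accomplished by the Borel--Weil--Bott theorem.

Individual cohomology groups have mostly been studied for $C=\bP^1$. Braverman--Finkelberg~\cite{BF2} and Kato~\cite{Kato} proved vanishing theorems on spaces of quasimaps. As the degree tends to infinity, the sections of dominant line bundles become dual global Weyl modules~\cite{BF2,KNS}. Tautological bundles on Quot schemes of $\bP^1$ are treated in~\cite{MOS,GLS}. For Quot schemes of torsion quotients in any genus, see~\cite{MN}.

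In this paper, we prove a Borel--Weil--Bott theorem for every curve and every flag variety, in large finite degree. In positive genus, dominance of a weight is replaced by effectivity of a divisor on $C$, and higher cohomology appears when that divisor is special.

\subsection{Line bundles on spaces of maps}
Let $G$ be a connected reductive group whose derived group is simple and simply connected. Let $I$ index the simple roots outside the Levi subgroup of $P$. The line bundles $\cO(\omega_i)$, $i\in I$, generate $\Pic(X)$. For a curve class $d$, set $d_i=\langle\omega_i,d\rangle$. We compactify the space of maps $u\colon C\to X$ of degree $d$ by the graph space
\[
\Md=\overline{M}_{g,0}\big(C\times X,(1,d)\big).
\]
We write $H^j_{\vir}(\Md,-)$ for cohomology on its standard derived enhancement. The alternating sum of these groups is the virtual Euler characteristic. In type A one may use Quot or hyperquot schemes instead, with the same result (see Section~\ref{sec:comp}).

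The bundles $u^*\cO(\omega_i)$ extend to line bundles $\bL_i$ on $\Md\times C$, pulled back from the space of quasimaps. For a tuple $M=(M_i)_{i\in I}$ of line bundles $M_i=\cO_C(\sum_p n_{i,p}\,p)$, the \emph{tautological line bundle} is the Deligne pairing
\[
\cL_M=\bigotimes_{i\in I}\bigotimes_{p\in C}\big(\bL_i|_{\Md\times\{p\}}\big)^{n_{i,p}} .
\]
Its \emph{weight} is $\lambda=\sum_{i\in I}\lambda_i\omega_i$, where $\lambda_i=\deg M_i$. We put $\lambda_i=0$ for $i\notin I$, and $|\lambda|=\sum|\lambda_i|$.

Let $(\ ,\ )$ be the multiple of the Killing form on cocharacters for which the long coroots have square length $2$.

\begin{definition}
The pair $(\lambda,d)$ is \emph{$a$-positive} if $d$ lifts to a degree $\tilde d$ for $G/B$ with
\[
\lambda_i+(\tilde d,\alpha_i^\vee)>a\qquad\text{for every simple coroot }\alpha_i^\vee .
\]
We say that $d$ is \emph{large} if this holds for a sufficiently large $a$.
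\end{definition}

When $X$ has Picard rank one, this is the usual meaning of $d\gg0$.

\subsection{The Borel--Weil--Bott theorem}
For a dominant weight $\lambda$, let $W(\lambda)$ be the \emph{local Weyl module} of the current algebra $\fg[z]$ at $z=0$. It is finite dimensional, and usually larger than the irreducible $\fg$-module of highest weight $\lambda$. The variety
\[
C^{(\lambda)}=\prod_{i\in I}\mathrm{Sym}^{\lambda_i}C
\]
parametrizes divisors $D=\sum_p\lambda_p\,p$ whose coefficients are dominant weights with sum $\lambda$. It carries a vector bundle $\cW$, the \emph{Weyl bundle}, with fibres $\cW_D=\bigotimes_pW(\lambda_p)$. It also contains the product of linear systems $|M|=\prod_i|M_i|$.

\begin{theorem}\label{thm:BWB}
Fix $M$, of weight $\lambda$, and let $d$ be large.
\begin{enumerate}[\normalfont(i)]
\item If some $M_i$ has no nonzero section, then $H^j_{\vir}(\Md,\cL_M)=0$ for all $j$.
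\item Otherwise, there are isomorphisms of $G$-representations
\[
H^j_{\vir}(\Md,\cL_M)\cong\bigoplus_{\sum j_i=j}
H^0\Big(|M|,\ \cW\otimes\boxtimes_i\,\cO(d_i-j_i)\Big)^{\!\vee}\otimes\bigotimes_{i\in I}\wedge^{j_i}H^1(C,M_i).
\]
\end{enumerate}
If $|M|$ is empty or a point, it is enough that $(\lambda,d)$ be $(2g+|\lambda|)$-positive.
\end{theorem}

In particular, every local Weyl module occurs on curves of sufficiently high genus.

\begin{cor}\label{cor:local}
Let $p\in C$ be a general point and $M_i=\cO_C(\lambda_ip)$ with $0\le\lambda_i\le g$. If $(\lambda,d)$ is $(2g+|\lambda|)$-positive, then
\[
H^\bullet_{\vir}(\Md,\cL_M)\cong W(\lambda)^\vee\otimes\wedge^\bullet\,\C^{\,g|I|-|\lambda|}.
\]
\end{cor}

\subsection{The Abel--Jacobi map}
Theorem~\ref{thm:BWB} comes from a statement in which the $G$-bundle on $C$ varies. Let $\cK^d_P$ be the stack of pairs consisting of a $G$-bundle $\cP$ on $C$ and a stable section of $\cP/P\to C$ of degree $d$. The line bundles $\bL_i$ define a proper morphism
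\[
\pi\colon\cK_P^d\to\Bun_G\times J,\qquad J=\prod_{i\in I}\Pic^{d_i}(C).
\]
Fix $c\in C$, and let $L_i$ be the Poincar\'e bundles on $J\times C$, trivialized along $c$. Put $\cO(\lambda)=\bigotimes_i(\bL_i|_c)^{\lambda_i}$. For dominant $\lambda$, the Weyl bundle can be twisted by $\cP$, and $\boxtimes_iL_i^{\boxtimes\lambda_i}$ descends to a line bundle $L^{(\lambda)}$ on $J\times C^{(\lambda)}$. We obtain a perfect complex on $\Bun_G\times J$:
\[
\cE=R\Gamma\big(C^{(\lambda)},\ \cW_{\cP}\otimes L^{(\lambda)}\big)^\vee .
\]
It lies in degrees $[-|\lambda|,0]$. In Section~\ref{sec:weyl} we construct a canonical morphism $\Phi\colon\cE\to R\pi_*\cO(\lambda)$.

\begin{theorem}\label{thm:main}
Let $(\lambda,d)$ be $2g$-positive. Then $R^j\pi_*\cO(\lambda)=0$ for $j>0$, and:
\begin{enumerate}[\normalfont(i)]
\item if $\lambda$ is not dominant, then $\pi_*\cO(\lambda)=0$;
\item if $\lambda$ is dominant, then $\Phi$ induces $\cH^0(\cE)\cong\pi_*\cO(\lambda)$;
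\item if $\lambda$ is dominant and $(\lambda,d)$ is $(2g+|\lambda|)$-positive, then $\Phi$ is an isomorphism.
\end{enumerate}
\end{theorem}

\begin{rem}
Part (ii) is uniform in $\lambda$. Once $(0,d)$ is $2g$-positive, it identifies the sections of $\cO(\lambda)$ on every derived fibre of $\pi$ with $H^0(C^{(\lambda)},\cW_\cP\otimes L^{(\lambda)})^\vee$, for all dominant $\lambda$. The hypothesis is nearly optimal for $X=\bP^1$. There it reads $\lambda_1+2d>2g$, while for $d\ge g$ and $\lambda_1+2d=2g-2$ the bundle $\cO(\lambda)$ is the canonical bundle of the general fibre $\bP^{2d+1-2g}$.
\end{rem}

\subsection{Application to Quot schemes}
Let $\Quot_d$ parametrize subsheaves $S\subset\cO_C^{\oplus N}$ of rank $r<N$ and degree $-d$, with universal subsheaf $\cS$. Here $\bL_r=\det\cS^\vee$, so $\cL_{\cO(mp)}=(\det\cS_p^\vee)^m$. Let $\nu=\sum_{i<r}\nu_i\omega_i$ be dominant and $D\in C^{(\nu)}$. Twisting the Weyl bundle of $\mathrm{GL}_r$ by $\cS$ gives a vector bundle $\cW_D(\cS)$ on $\Quot_d$. If $D=\sum_a\omega_{k_a}p_a$ with distinct points $p_a$, then
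\[
\cW_D(\cS)=\bigotimes_a\wedge^{k_a}\cS_{p_a}.
\]
The next theorem concerns ordinary sheaf cohomology.

\begin{theorem}\label{thm:quot}
Let $M$ be a line bundle of degree $m$ on $C$. For $d\gg0$,
\[
H^j\big(\Quot_d,\ \cW_D(\cS)^\vee\otimes\cL_M\big)\cong
H^0\big(\{D\}\times|M|,\ \cW(d-j)\big)^\vee\otimes\wedge^jH^1(C,M).
\]
Here $\cW$ is the Weyl bundle of $\mathrm{GL}_N$ of weight $\nu+m\omega_r$, and the right side is zero if $|M|$ is empty.
\end{theorem}

The products $\prod_{i<r}(\wedge^i)^{\nu_i}\cdot\det^m$ form a basis of the representation ring of $\mathrm{GL}_r$. So each invariant in \cite[Theorem~1.3]{SZ} is, for $d\gg0$, an integer combination of the Euler characteristics of these groups.

\begin{example}
Take $\nu=0$ and $M$ general. For $m<g$ all groups vanish. For $m=g$ the only group is $H^0\cong(\wedge^r\C^N)^{\vee\otimes g}$. This explains the values $0$ and $\binom Nr^g$ in \cite[Corollary~4.7]{SZ}. For $g=0$ and $m=1$ we get $\dim H^0=(d+1)\binom Nr$, as in \cite[Corollary~4.3]{SZ}. The case $\lambda=0$ of Theorem~\ref{thm:main} gives $R\pi_*\cO_{\Quot_d}=\cO_{\Pic^d(C)}$ for $d\gg0$, as asked in \cite[Remark~1.4]{SZ}.
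\end{example}

\subsection{Future directions}
We do not determine the cohomology in small degree, where Bott-type reflections should contribute. For $r>1$, we also do not treat the level structures $\det R\Gamma(C,\cS^\vee)^{-\ell}$, or the individual groups of an arbitrary Schur functor of $\cS_p$. It would be interesting to know whether part (iii) of Theorem~\ref{thm:main} holds under the uniform hypothesis of part (ii).

\subsection{Plan of the paper}
Section~\ref{sec:prelim} introduces the compactifications and the Weyl bundle. In Section~\ref{sec:van}, we embed a space of quasimaps into spaces of higher degree by adding base points, and show that the images are unions of log canonical centres. This resolves $\pi_*\cO(\lambda)$ by the corresponding sheaves in higher degree. In Section~\ref{sec:direct}, we identify the terms of that resolution and match it with a Koszul complex on $C^{(\lambda)}$, proving Theorem~\ref{thm:main}. Section~\ref{sec:app} deduces Theorems~\ref{thm:BWB} and~\ref{thm:quot} by a Fourier--Mukai transform.

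\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation}
Fix a maximal torus and a Borel subgroup $T\subset B\subset P$. Let $N^\pm$ be the unipotent radicals of $B$ and of its opposite, and let $\rho$ be half the sum of the positive roots. Choose characters $\omega_i$ of $T$ dual to the simple coroots. Let $V_i$ be the irreducible representation with highest weight vector $v_i$ of weight $\omega_i$. For $\mathrm{GL}_N$ we take $V_i=\wedge^i\C^N$. The bundle $\cO(\mu)$ on $G/P$ is associated with the character $-\mu$. A degree is a homomorphism from the character group of $P$ to $\mathbb Z$, and $\Bun_G$ denotes the connected component that it determines.

For a vector space $A$, let $\Gamma^kA\subset A^{\otimes k}$ be the symmetric tensors. Its dual is the space of functions on $A$ that are homogeneous polynomials of degree $k$ on each finite-dimensional subspace. For a tuple $f=(f_i)$ put $f^{(\lambda)}=\bigotimes_if_i^{\otimes\lambda_i}$. Such tensors span
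\begin{equation}\label{eq:span}
H^0\big(C^{(\lambda)},L^{(\lambda)}\big)=\bigotimes_i\Gamma^{\lambda_i}H^0(C,L_i).
\end{equation}

A \emph{chart} is a smooth morphism from an irreducible affine variety $U$ to $\Bun_G\times J$. All assertions of Theorem~\ref{thm:main} can be checked on charts.

\subsection{Compactifications}\label{sec:comp}
A \emph{quasi-reduction} of $\cP$ with line bundles $L=(L_i)_{i\in I}$ is a tuple $s$ of nonzero sections $s_i\in H^0(C,V_{i,\cP}\otimes L_i)$ that generically lies in the cone over $G/P\subset\prod\bP(V_i)$. It is a \emph{reduction} if no $s_i$ has a zero. Every quasi-reduction has the form $f\sigma=(f_i\sigma_i)$, where $\sigma$ is a reduction and the $f_i$ are sections of line bundles. Quasi-reductions of degree $d$ form Drinfeld's stack $\Bunb_P^d$; see~\cite{BG}. It is projective over $\Bun_G\times J$, and $\cO(\mu)$ is relatively ample if $\mu_i>0$ for all $i\in I$. Its universal line bundles are $\bL_i=\cO(\omega_i)\otimes L_i$.

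A \emph{smooth model} is an irreducible smooth stack with a proper Deligne--Mumford morphism to $\Bunb_P^d$ that is an isomorphism over $\Bun_P^d$. We use two of them.

The first is $\cK_P^d$, studied by Campbell \cite[Propositions~2.4.1 and~4.4.1, \S3]{Cam} for $P=B$. The same proofs apply to any $P$. Indeed, $\cK_P^d$ is open in the stack of nodal genus $g$ curves $\widetilde C\to C$ of degree one with a $P$-bundle on $\widetilde C$. Hence it is smooth over the stack of such curves, which is smooth with normal crossing boundary. The second is Laumon's stack of flags of subsheaves, for $G=\mathrm{GL}_N$. It is open in a tower of vector bundle stacks of extensions over a product of stacks of coherent sheaves on $C$.

The derived fibres of these models over the trivial bundle are the derived graph space and the derived (hyper)quot scheme. Over a chart, the coarse space of a smooth model has quotient singularities, which are rational. A common resolution shows that $R\pi_*\cO(\lambda)$ is the same for all smooth models.

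\begin{lem}\label{lem:normal}
Let $Q^d$ be the normalization of $(\Bunb_B^d)_{\mathrm{red}}$. Then $Q^d\to\Bunb_B^d$ is bijective, and every morphism from a normal variety to $\Bunb_B^d$ lifts uniquely to $Q^d$.
\end{lem}

\begin{proof}
The fibres of $\cK_B^d\to\Bunb_B^d$ are products of fibres of evaluation maps $\overline M_{0,1}(G/B,\beta)\to G/B$. The source of such a map is connected~\cite{KP}. By equivariance it equals $G\times^BF$, where $F$ is a fibre. Since $B$ is connected, $F$ is nonempty and connected. As $\cK_B^d$ surjects onto $Q^d$, the first claim follows. The second holds because a finite bijection from a reduced scheme to a normal complex variety is an isomorphism.
\end{proof}

\subsection{Weyl bundles}\label{sec:weyl}
Let $\lambda$ be dominant and let $C^\circ=\operatorname{Spec}A\subset C$ be open. Write $\fg_A=\fg\otimes A$. The coordinate ring of $(C^\circ)^{(\lambda)}$ is
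\[
A_\lambda=\bigotimes_i\Gamma^{\lambda_i}A=\bigotimes_i\Gamma^{\lambda_i}(v_i\otimes A),
\]
and the second description makes it a $\fb_A$-module. Let $y_i$ be the negative simple root vectors. Set
\[
\bV_A=\sU(\fg_A)\otimes_{\sU(\fb_A)}A_\lambda=\sU(\fn_A^-)\otimes A_\lambda,
\qquad
\bW_A=\bV_A\Big/\sum_i\sU(\fg_A)\,\big(y_i^{\lambda_i+1}\otimes A_\lambda\big).
\]
By~\cite{CFK}, $\bW_A$ is the global Weyl module of highest weight $\lambda$. We need the following known facts.
\begin{itemize}
\item $\bW_A$ is finitely generated over $A_\lambda$. Its fibre at $\sum\lambda_pp$ is $\bigotimes_pW(\lambda_p)$, on which $\fg_A$ acts through finite Taylor expansions at the points $p$ \cite{FL,CFK}.
\item $\dim W(\mu)=\prod_i(\dim W(\omega_i))^{\mu_i}$ \cite{CL,FoL,Naoi}.
\end{itemize}
Thus $\bW_A$ is locally free and compatible with shrinking $C^\circ$. These modules glue to the Weyl bundle $\cW$. This globalization also appears in~\cite{Xu}; compare~\cite{DFF}.

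Let $\mathcal G$ be the smooth group scheme over $C^{(\lambda)}$ with fibres $G(\cO_C/\cO_C(-k\sum_iD_i))$, for a fixed $k\gg0$.

\begin{lem}\label{lem:jets}
The action of $\fg_A$ integrates to an action of $\mathcal G$ on $\cW$. A jet $b$ with values in $P$ acts on the highest weight line by $\prod_i\mathrm{Nm}_{D_i}\omega_i(b)$.
\end{lem}

\begin{proof}
Over the dense open set of reduced divisors, the fibres are tensor products of the modules $W(\omega_i)$. The action integrates there, since the derived group is simply connected. The jets of $N^\pm$ act regularly over all of $C^{(\lambda)}$ by exponentials, and the jets of the connected centre act by norms. A sufficiently long product of these subgroup schemes surjects onto $\mathcal G$. A rational function on a normal variety is regular if its pullback under a surjection of irreducible varieties is regular. Hence the matrix coefficients extend to $\mathcal G$. The last assertion can be checked on Lie algebras.
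\end{proof}

Twisting by the jets of $\cP$ defines $\cW_\cP$. By Lemma~\ref{lem:jets}, a reduction $\sigma$ determines a highest weight section
\[
w_\sigma\in H^0\big(C^{(\lambda)},\cW_\cP\otimes L^{(\lambda)}\big).
\]
For a quasi-reduction $s=f\sigma$ we put $w_s=f^{(\lambda)}w_\sigma$.

On a smooth model, or on $Q^d$, these sections vary algebraically. Indeed, $w_s(D)$ is regular in $(s,D)$ as long as $D$ avoids the zeros of $s$, and the remaining locus has codimension at least two. We obtain a map $\cO(-\lambda)\to L\pi^*\cE^\vee$. The adjoint of its dual is the morphism
\[
\Phi\colon\cE\to R\pi_*\cO(\lambda).
\]
On a fibre, $\Phi$ sends a linear functional $\ell$ to the homogeneous function $s\mapsto\ell(w_s)$.

\subsection{Log canonical centres}
We use the following results of Ambro and Fujino; see~\cite{Amb}, \cite[\S\S8--9]{Fuj} and~\cite{Kol}.

\begin{theorem}\label{thm:AF}
Let $(Y,\Delta)$ be a log canonical pair, and give unions of log canonical centres their reduced structure.
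\begin{enumerate}[\normalfont(i)]
\item Every such union is seminormal. The scheme-theoretic intersection of two such unions is reduced, and is again such a union.
\item Let $\pi\colon Y\to U$ be projective, and let $H$ be a Cartier divisor with $H-K_Y-\Delta$ relatively ample. For every such union $Z$, possibly empty, $R^j\pi_*(\mathcal I_Z(H))=0$ for $j>0$.
\end{enumerate}
\end{theorem}

\section{Vanishing results}\label{sec:van}

In this section $P=B$. The method combines discrepancy calculations on the Kontsevich resolution, as in Braverman--Finkelberg~\cite{BF1}, with the idea of Kumar--Schwede~\cite{KS} of treating Schubert boundaries as log canonical pairs.

\subsection{Adding base points}
Let $\xi$ be the sum of the positive coroots and $\xi_i=\langle\omega_i,\xi\rangle>0$. For an effective divisor $E$ on $C$, write $L(\xi E)=(L_i(\xi_iE))$. Over a chart $U$, let $Q_E$ be the normalized space of quasi-reductions with line bundles $L(\xi E)$. It is a smooth base change of $Q^{d+\xi\deg E}$. Let $\cF_E$ be the direct image of $\cO(\lambda)$ from $Q_E$ to $U$.

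For $E\le E'$, Lemma~\ref{lem:normal} gives a finite injective morphism $Q_E\to Q_{E'}$, and hence a restriction map $\cF_{E'}\to\cF_E$. Fix distinct points $p_1,\dots,p_n\in C$ and an integer $m\ge1$. A subset $S\subset[n]=\{1,\dots,n\}$ used as a subscript stands for the divisor $m\sum_{j\in S}p_j$.

\begin{prop}\label{prop:MV}
The stack $Q^d$ has rational singularities. If $n\ge1$ and $(\lambda,d)$ is $(2g-2+n)$-positive, then $R\pi_*\cO(\lambda)=\cF_\emptyset$, and the alternating sums of restriction maps form an exact sequence
\begin{equation}\label{eq:MV}
\cF_{[n]}\to\bigoplus_{|S|=n-1}\cF_S\to\cdots\to\bigoplus_{|S|=1}\cF_S\to\cF_\emptyset\to0 .
\end{equation}
\end{prop}

The proof follows two calculations.

\subsection{Canonical class calculations}
Let $\cK_n$ be the variant of $\cK_B^d$ with marked points $x_j\in\widetilde C$ lying over $p_j$. It is smooth over the stack $\mathfrak C_n$ of such marked curves. The fibres over $(p_1,\dots,p_n)$ of the Fulton--MacPherson spaces $C[n+k]\to C^n$ form a smooth atlas of $\mathfrak C_n$. So $\cK_n$ is smooth and irreducible, and the complement of $\Bun_B^d$ has normal crossings.

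At a general boundary point, $\widetilde C$ has one rational tail, of some degree $\beta>0$. Let $\Delta_\beta$ be the divisor where the tail is unmarked, and $\Delta_{\beta,j}$ the divisor where it contains $x_j$. Put
\[
|\beta|=\langle\rho,\beta\rangle,\qquad q(\beta)=\tfrac12(\beta,\beta),\qquad
H_\mu=\sum_i\langle\mu,\alpha_i^\vee\rangle\,c_1(\cO(\omega_i)),
\]
and let $d^*$ be the rational weight $(d,\cdot)$. Define $\kappa>0$ by $\sum_{\alpha>0}\langle\alpha,x\rangle^2=\kappa\,(x,x)$, and set $\theta=-K_{\Bun_G}/2\kappa$.

\begin{lem}\label{lem:can}
In $\Pic(\cK_n)\otimes\Q$, modulo classes from $\Bun_{G/[G,G]}\times J$, we have
\begin{align}
K_{\cK_n}&\equiv\tfrac12K_{\Bun_G}+(2g-2)H_\rho+\sum(|\beta|-2)\Delta_\beta+\sum(|\beta|-1)\Delta_{\beta,j},\label{eq:K}\\
\theta&\equiv\sum q(\beta)\Delta_\beta+\sum q(\beta)\Delta_{\beta,j}-H_{d^*},\label{eq:theta}\\
c_1(\mathrm{ev}_j^*\cO(\rho))&\equiv H_\rho-\sum_\beta|\beta|\,\Delta_{\beta,j}.\label{eq:ev}
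\end{align}
\end{lem}

\begin{proof}
We may remove the curves with more than one node. The universal curve, with projection $\varpi$, is then the blow-up of $\cK_n\times C$ along a section over the boundary. Let $e_\Delta$ be the exceptional divisor over a boundary divisor $\Delta$, and let $\beta(\Delta)$ be the degree of its tail. Then $\varpi_*(e_\Delta^2)=-\Delta$, and $\varpi_*(e_\Delta\cdot h)=0$ for a divisor class $h$ pulled back from $\cK_n\times C$.

Let $l_\mu$ be the first Chern class of the pullback of $\cO(\mu)$ to the universal curve, and let $\omega$ be the relative canonical class. Then
\[
l_\mu=H_\mu+b_\mu-\sum_\Delta\langle\mu,\beta(\Delta)\rangle e_\Delta,\qquad \omega=K_C+\sum_\Delta e_\Delta .
\]
Here $b_\mu$ comes from $\Bun_{G/[G,G]}\times J\times C$ and has degree $\langle\mu,d\rangle$ on $C$. Restriction to $x_j$ gives~\eqref{eq:ev}. By Grothendieck--Riemann--Roch,
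\[
K_{\Bun_G}=c_1(R\varpi_*\fg)=\sum_{\alpha>0}\varpi_*(l_\alpha^2)\equiv2\kappa H_{d^*}-2\kappa\sum_\Delta q(\beta(\Delta))\,\Delta .
\]
This is~\eqref{eq:theta}. In the same way,
\begin{align*}
K_{\cK_n/\mathfrak C_n}=c_1(R\varpi_*\fb)&=\tfrac12\sum_{\alpha>0}\varpi_*(l_\alpha^2+l_\alpha\,\omega)\\
&\equiv\tfrac12K_{\Bun_G}+(2g-2)H_\rho+\sum_\Delta|\beta(\Delta)|\,\Delta .
\end{align*}

It remains to find $K_{\mathfrak C_n}$, which is a combination of boundary divisors. Near an unmarked tail, two auxiliary points give the atlas $C\times C$. Its relative canonical class is the sum of two cotangent line classes, namely $K_{C\times C}$ plus twice the diagonal. So the coefficient is $-2$. Near a tail containing $x_j$, one auxiliary point gives the atlas $C$, with relative canonical class $K_C+p_j$. So the coefficient is $-1$. This proves~\eqref{eq:K}.
\end{proof}

\subsection{Hecke modifications}
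Let $\cY$ be the stack of $G$-bundles with a flag at each $p_j$. If $\phi_j$ is the class of $\cO(\rho)$ on the $j$-th flag, then $K_\cY=K_{\Bun_G}-2\sum\phi_j$. Each simple reflection of the affine Weyl group at $p_j$ defines a $\bP^1$-bundle $\cY\to\cY_0$ over a stack of parahoric bundles. We call a point of $\cY\times_{\cY_0}\cY$ a \emph{step}.

Choose a reduced word for the open Iwahori cell of the affine Schubert variety $\overline{\mathrm{Gr}}{}^{m\xi}$. Let $\Hk$ be the stack of chains of steps that follow this word at each of $p_1,\dots,p_n$. Denote the two ends by $t,t'\colon\Hk\to\cY$, with underlying bundles $\cP$ and $\cP'$. A fibre of $t$ is a product of Bott--Samelson varieties. Recording $\cP'$ maps it onto $\prod_j\overline{\mathrm{Gr}}{}^{m\xi}$, isomorphically over the open cell.

Let $\partial\subset\Hk$ be the sum of the divisors where one step is trivial. The map $t'$ is a tower of $\bP^1$-bundles, and $\partial$ has relative simple normal crossings. On $\cY\times_{\cY_0}\cY$, the canonical class plus the diagonal is half the sum of the two pullbacks of $K_\cY$. Summing over the steps gives a form of Ramanathan's formula:
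\begin{equation}\label{eq:BS}
K_{\Hk}+\partial=\tfrac12\big(t^*K_\cY+t'^*K_\cY\big).
\end{equation}

Proposition~\ref{prop:MV} is local in the smooth topology, so we may assume that $U$ is smooth over $\cY\times J$. Let $\tK$ parametrize a point $(y,L)$ of $U$, a chain starting at $y$, and a point of $\cK_n$ over $(\cP',L)$. This is a smooth Deligne--Mumford stack, proper over $U$. Let $\tK_S\subset\tK$ be the locus where all steps at the points $p_j$, $j\notin S$, are trivial.

Since $V_{i,\cP'}\subset V_{i,\cP}(m\xi_i\sum p_j)$, a quasi-reduction of $\cP'$ with line bundles $L$ is also a quasi-reduction of $\cP$ with line bundles $L(m\xi\sum p_j)$. This defines a proper morphism
\[
\tau\colon\tK\to Q_{[n]},
\]
compatible with the bundles $\cO(\omega_i)$.

\begin{lem}\label{lem:bir}
The morphism $\tau$ is birational, and $\tau(\tK_S)$ is the image of $Q_S$.
\end{lem}

\begin{proof}
Clearly $\tau(\tK_S)$ lies in the image of $Q_S$. Conversely, let $\sigma\in Q_S$ be a reduction. Trivialize the corresponding $B$-bundle near each $p_j$, $j\in S$, and modify it by $z^{-m\xi}$, where $z$ is a local coordinate. The resulting $G$-bundle $\cP'$ is the end of some chain, and $\sigma$ is a reduction of $\cP'$ with line bundles $L$. Reductions are dense in $Q_S$, so the second claim follows.

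Now let $\sigma\in Q_{[n]}$ be a reduction that is opposite to the given flag at each $p_j$. At any preimage of $\sigma$, the vector $z^{-m\xi_i}v_i$ lies in the lattice $V_{i,\cP'}$. It is primitive there, because $V_{i,\cP'}\subset z^{-m\xi_i}V_{i,\cP}$. So $\cP'$ lies in the intersection of $\overline{\mathrm{Gr}}{}^{m\xi}$ with the $N^+(\C(\!(z)\!))$-orbit of $z^{-m\xi}$. This intersection is the single point $z^{-m\xi}$; see \cite[\S3]{MV}. By oppositeness, this point lies in the open cell. Thus $\sigma$ has one preimage, and it has no automorphisms. Such points are dense on both sides, because both stacks are irreducible before the smooth base change to $U$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:MV}}
We now work on $\tK$, with $\equiv$ denoting $\Q$-linear equivalence modulo classes from $U$. Let $\Sigma_j$ be the divisor where the value of the stable section at $x_j$ is not opposite to the flag of $\cP'$. By~\eqref{eq:ev},
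\[
\Sigma_j\equiv\phi_j+H_\rho-\sum_\beta|\beta|\,\Delta_{\beta,j}.
\]

The class $\theta$ of $\cP'$ is semiample over $U$. Indeed, for $E=k\sum p_j$ with $k\gg0$, the lattice $\fg_{\cP'}$ defines a subspace of $\fg_\cP(E)/\fg_\cP(-E)$. Up to a line bundle from $U$, the Pl\"ucker bundle pulls back to $\det R\Gamma(\fg_{\cP'})^{-1}$. Let $\Theta\equiv\theta$ be a general effective $\Q$-divisor with small coefficients, and set
\[
\Omega=\partial+\sum_j\Sigma_j+\Theta+\sum\big(2-|\beta|-q(\beta)\big)\Delta_\beta+\sum\big(1-q(\beta)\big)\Delta_{\beta,j}.
\]
By~\eqref{eq:BS} we have $K_{\tK}+\partial\equiv K_{\cK_n}-\frac12K_{\Bun_G}-\sum\phi_j$. Substituting \eqref{eq:K} and~\eqref{eq:theta}, all boundary terms cancel:
\begin{equation}\label{eq:crepant}
K_{\tK}+\Omega\equiv(2g-2+n)H_\rho-H_{d^*}.
\end{equation}

The pair $(\tK,\Omega)$ is sub-log canonical. To see this, omit $\Theta$, which is harmless by Bertini's theorem. Locally in the smooth topology, what remains is a product of two kinds of factors. One is a normal crossing pair with coefficients at most $1$. The others are $n$ copies of $G/B$ with the complement of the open cell, and these are log canonical by~\cite{KS}. For $S\ne[n]$, the components of $\tK_S$ are strata of $\partial$, and hence log canonical centres.

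A tail of degree $\beta$ attached at a fixed point has $2|\beta|-2$ moduli, and one more if it is marked. So $\tau$ contracts every $\Delta_{\beta,j}$, and every $\Delta_\beta$ with $|\beta|\ge2$. If $\beta$ is a simple coroot, then $\Delta_\beta$ has coefficient $1-q(\beta)\in[0,1)$ and trivial generic stabilizer. Hence $\tau_*\Omega$ is effective. The right side of~\eqref{eq:crepant} is pulled back from $Y=Q_{[n]}$. Therefore $(Y,\tau_*\Omega)$ is a log canonical pair with crepant pullback $(\tK,\Omega)$.

For $n=0$, the divisor $\Omega$ has normal crossings and all its coefficients are less than $1$. The pair is then Kawamata log terminal, so $Q^d$ has rational singularities. Thus $R\pi_*\cO(\lambda)$ may be computed on $Q^d$.

Let $n\ge1$. By Lemma~\ref{lem:bir}, the image of $Q_S$ in $Y$ is a union of log canonical centres for $S\ne[n]$. It is seminormal, so $Q_S\to Y$ is a closed embedding. Put $Y_j=Q_{[n]\setminus\{j\}}$ and $Z=\bigcup_jY_j$. Then $Q_S=\bigcap_{j\notin S}Y_j$. By Theorem~\ref{thm:AF}(i), all intersections of unions of the $Y_j$ are reduced. Induction on the number of $Y_j$ then gives the exact Mayer--Vietoris sequence
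\[
0\to\mathcal I_Z\to\cO_Y\to\bigoplus_{|S|=n-1}\cO_{Q_S}\to\cdots\to\cO_{Q_\emptyset}\to0 .
\]
By~\eqref{eq:crepant}, the positivity hypothesis says that $H_\lambda-K_Y-\tau_*\Omega$ is ample over $U$. Apply Theorem~\ref{thm:AF}(ii) to the empty set, to $Z$ and to each $Q_S$ with $S\neq[n]$. After twisting by $\cO(\lambda)$, no term of the sequence has higher direct images. Pushing forward proves the proposition. \qed

\section{Direct images and Weyl modules}\label{sec:direct}

Throughout this section $(\lambda,d)$ is $2g$-positive. We keep $P=B$ until Section~\ref{sec:partial}.

\subsection{Sections as functionals on Weyl modules}
A section of $\cO(\lambda)$ restricts, over a point $(\cP,L)$, to a function of the quasi-reduction $s$ that is homogeneous of degree $\lambda_i$ in $s_i$.

\begin{prop}\label{prop:upper}
Let $\varphi\in\cF_\emptyset(U)$ and let $(\cP,L)$ be a point of $U$. If $\lambda$ is not dominant, then $\varphi(s)=0$ for every quasi-reduction $s$ over this point. If $\lambda$ is dominant, there is a linear functional $\ell$ with $\varphi(s)=\ell(w_s)$ for all such $s$.
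\end{prop}

\begin{proof}
It suffices to treat any finite set of quasi-reductions, since $\ell$ exists as soon as $\varphi$ respects all linear relations among the $w_s$. Choose $C^\circ=C\setminus E=\operatorname{Spec}A$, and trivializations of $\cP$ and $L$ on $C^\circ$, so that each member of the finite set has the form
\[
\gamma\cdot(f_iv_i),\qquad\gamma\in N^-(A),\quad0\ne f_i\in A .
\]
This is possible after a general constant change of trivialization and a shrinking of $C^\circ$. The corresponding section $w_s$ restricts to $\gamma\cdot f^{(\lambda)}\in\bW_A$.

Adding $\xi$ to $d$ preserves positivity. So Proposition~\ref{prop:MV} with $n=m=1$, applied repeatedly, extends $\varphi$ compatibly to $\cF_{kE}(U)$ for all $k$. This defines $\varphi(s)$ for every quasi-reduction $s$ with entries in $A$. An algebraic family of these has bounded poles. By Lemma~\ref{lem:normal}, $\varphi$ is regular on every such family with a smooth base.

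Put $\psi(\gamma,f)=\varphi(\gamma\cdot(f_iv_i))$. Let $\gamma$ vary in a finite-dimensional subgroup, and let each $f_i$ vary among the nonzero vectors of a finite-dimensional subspace of dimension at least two. By Hartogs' theorem, $\psi$ extends to a polynomial, homogeneous of degree $\lambda_i$ in $f_i$. If some $\lambda_i$ is negative, then $\psi=0$.

Suppose that $\lambda$ is dominant. Then $\psi(\gamma,\cdot)$ is a linear functional on $A_\lambda$. Define $\ell$ on $\bV_A=\sU(\fn_A^-)\otimes A_\lambda$ by
\[
\ell(x\otimes a)=(x\psi)(1,a),
\]
where $x$ acts as a left-invariant differential operator in $\gamma$. Taylor's formula gives
\[
\psi(\exp x,f)=\sum_k\ell\big(x^k\otimes f^{(\lambda)}\big)/k!\qquad(x\in\fn^-_A).
\]
So it remains to show that $\ell$ factors through $\bW_A$.

Let $\fp_i=\fb+\C y_i$, and let $T_i\subset V_i$ be the plane spanned by $v_i$ and $y_iv_i$. Let $R_i$ be the kernel of the natural map of $(\fp_i)_A$-modules
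\[
\sU(y_i\otimes A)\otimes A_\lambda\longrightarrow\Gamma_i:=\Gamma^{\lambda_i}(T_i\otimes A)\otimes\bigotimes_{j\ne i}\Gamma^{\lambda_j}(v_j\otimes A).
\]
Any nonzero $s_i\in T_i\otimes A$, together with nonzero $s_j\in v_j\otimes A$ for $j\ne i$, forms a quasi-reduction. By Hartogs' theorem again, for fixed $\gamma$ the function $s\mapsto\varphi(\gamma s)$ on these tuples is a linear functional on $\Gamma_i$. Its value at $\exp(y_i\otimes a)f^{(\lambda)}$ is $\psi(\gamma\exp(y_i\otimes a),f)$.

Consequently, if $\sum_kx_k\otimes a_k\in R_i$, then $\sum_k(x_k\psi)(\gamma,a_k)=0$ for every $\gamma$. Differentiating in $\gamma$ shows that $\ell$ vanishes on $\sU(\fn_A^-)R_i$. Since $R_i$ is stable under $\fb_A$, this subspace equals $\sU(\fg_A)R_i$. Finally, $R_i$ contains $y_i^{\lambda_i+1}\otimes A_\lambda$. Hence $\ell$ vanishes on the relations of $\bW_A$.
\end{proof}

\subsection{A dominance lemma}
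The next lemma is stated for any parabolic subgroup $P\supset B$, including $P=G$.

\begin{lem}\label{lem:dom}
Suppose $\langle\alpha_j,d\rangle\ge2g$ for all $j\notin I$. Then the morphism
\[
\Bun_B^d\to\Bun_P\times\prod_{j\notin I}\Pic^{d_j}(C)
\]
is smooth on a dense open substack.
\end{lem}

\begin{proof}
The source is smooth and irreducible, so we need one $B$-bundle at which the differential is surjective. The bundle associated with $\fp/\fb$ is filtered by line bundles $L_\alpha$ of degree $\langle\alpha,d\rangle\ge2g$. Thus $H^1(\fb)\to H^1(\fp)$ is surjective.

For $j\notin I$, its kernel contains the image of $H^0(L_{\alpha_j})$. The induced map $H^0(L_{\alpha_j})\to H^1(\cO_C)\otimes\mathfrak t$ is, up to sign, cup product with $e_j\otimes\alpha_j^\vee$. Here $e_j\in H^1(L_{\alpha_j}^{-1})$ is the $j$-th extension class of the $B$-bundle. These classes can be prescribed arbitrarily, since $B/[N^+,N^+]$-bundles on a curve lift to $B$.

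Choose $g$ points that impose independent conditions on both $H^0(L_{\alpha_j})$ and $H^0(K_C)$. Let $e_j\in H^0(K_C\otimes L_{\alpha_j})^\vee$ be the sum of the evaluations at these points. Then cup product with $e_j$ has rank $g$, as required.
\end{proof}

\subsection{Large twists}
Let $\lambda$ be dominant. Define $\cE_S$ like $\cE$, with $L$ replaced by $L(m\xi\sum_{j\in S}p_j)$. Since $w_{fs}=f^{(\lambda)}w_s$, the maps $\Phi_S\colon\cE_S\to\cF_S$ commute with restriction in $S$.

\begin{prop}\label{prop:stable}
Fix a chart $U$ and a nonempty $S$. For $m\gg0$, the complex $\cE_S$ is a vector bundle on $U$ and $\Phi_S$ is an isomorphism.
\end{prop}

\begin{proof}
The line bundle $\cO(\xi\sum_{j\in S}p_j)^{(\lambda)}$ is ample. By Serre vanishing, $\cE_S$ is a vector bundle for $m\gg0$. We claim that for $m\gg0$ the sections $w_s$ span the fibre of $\cE_S^\vee$ at every point of $U$.

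First fix $(\cP,L)$ over an algebraically closed field. The bundle $\cP$ is trivial on an affine neighbourhood $\operatorname{Spec}A$ of any given divisor $D$. Every $\gamma\in N^-(A)$ extends to a reduction on $C$, and the highest weight vectors of these reductions span $\cW_D$. So finitely many reductions $\sigma_a$, with line bundles $L_a$, give a surjection
\[
\bigoplus_a\big(L_a^{(\lambda)}\big)^{-1}\to\cW_\cP .
\]
After tensoring with $L(m\xi\sum_{j\in S}p_j)^{(\lambda)}$ for $m\gg0$, it is surjective on global sections. By~\eqref{eq:span}, the image is spanned by sections $w_{f\sigma_a}$. Apply this at the geometric generic point of an irreducible closed subset of $U$, spread out, and use relative Serre vanishing. One bound on $m$ then works on a dense open part of that subset. The claim follows by noetherian induction.

By the claim, $\Phi_S\otimes\C(x)$ is injective for every closed point $x\in U$. For general $x$, the fibre of $Q_S$ is reduced and $\cF_S$ commutes with base change. So $\Phi_S\otimes\C(x)$ is also surjective there, by Proposition~\ref{prop:upper}.

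By Lemma~\ref{lem:dom} with $P=G$, every component of $Q_S$ dominates $U$. Thus $\cF_S$ is torsion free, and hence locally free outside codimension two. On that locus, $\Phi_S$ is a fibrewise injective map between bundles of the same rank, hence an isomorphism. Therefore $\cE_S\subset\cF_S\subset\cF_S^{\vee\vee}=\cE_S$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} for $G/B$}
The higher direct images vanish by Proposition~\ref{prop:MV}. Part (i) follows from Proposition~\ref{prop:upper}, because $Q^d$ is reduced.

Let $\lambda$ be dominant, and suppose that $(\lambda,d)$ is $(2g-2+n)$-positive for some $n\ge2$. Fix a chart, and choose $m$ so that Proposition~\ref{prop:stable} applies to every nonempty $S\subset[n]$. Consider the complex
\[
\mathcal C=\Big[\cE_{[n]}\to\cdots\to\bigoplus_{|S|=1}\cE_S\Big]
\]
in degrees $1-n,\dots,0$. By Propositions~\ref{prop:MV} and~\ref{prop:stable},
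\begin{equation}\label{eq:C}
\cH^0(\mathcal C)=\cF_\emptyset,\qquad\cH^j(\mathcal C)=0\quad\text{for }1-n<j<0 .
\end{equation}

Let $Z_j\subset C^{(\lambda)}$ be the zero divisor of the canonical section of $\cO(m\xi p_j)^{(\lambda)}$. It is supported on the divisors that contain $p_j$. Any $k$ of the $Z_j$ meet in codimension $k$ or not at all. So the Koszul complex $\bigotimes_j[\cO\to\cO(Z_j)]$ is quasi-isomorphic to $\mathcal T[-n]$, where $\mathcal T$ is a line bundle on $\bigcap_jZ_j$. Tensor it with $\cW_\cP\otimes L^{(\lambda)}$, push forward to $U$, and dualize. We get a distinguished triangle
\begin{equation}\label{eq:tri}
\mathcal C\to\cE\to R\Gamma\big(C^{(\lambda)},\mathcal T\otimes\cW_\cP\otimes L^{(\lambda)}\big)^\vee[n].
\end{equation}
Its last term lies in degrees at most $-n$.

Take $n=2$. Then \eqref{eq:C} and~\eqref{eq:tri} give $\cH^0(\cE)\cong\cH^0(\mathcal C)\cong\cF_\emptyset$. This isomorphism is $\cH^0(\Phi)$, since $\Phi$ commutes with restriction. This proves (ii).

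For (iii), take $n=|\lambda|+2$. Then $\bigcap_jZ_j$ is empty, so $\cE\cong\mathcal C$. By~\eqref{eq:C}, the cohomology of $\cE$ lies in degrees $0$ and $-|\lambda|-1$. But $\cE$ lies in degrees $[-|\lambda|,0]$. Hence $\cE=\cH^0(\cE)$, and (iii) follows from (ii). \qed

\subsection{Partial flag varieties}\label{sec:partial}
Let $P$ be arbitrary, and choose a lift $\tilde d$ that satisfies the relevant positivity condition. For $j\notin I$ we have $\langle\alpha_j,\tilde d\rangle\ge(\tilde d,\alpha_j^\vee)>2g$. Projection and stabilization define a proper morphism
\[
h\colon\cK_B^{\tilde d}\to\cK_P^d\times\prod_{j\notin I}\Pic^{\tilde d_j}(C),
\]
which is surjective by Lemma~\ref{lem:dom}.

For a proper surjection onto a complex variety with rational singularities, the map $\cO\to Rh_*\cO$ splits; see~\cite{Kov} and \cite[Theorem~2.12]{Bhatt}. We apply this to coarse spaces over a chart. After flat pullback along the additional Picard factors, $\Phi_B$ factors as
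\[
\cE\xrightarrow{\ \Phi_P\ }R\pi_{P*}\cO(\lambda)\xrightarrow{\ h^*\ }R\pi_{B*}\cO(\lambda),
\]
and $h^*$ is split injective. The vanishing statements for $B$ therefore imply those for $P$. If the composite is an isomorphism in some cohomological degree, then so are both factors. This completes the proof of Theorem~\ref{thm:main}. \qed

\section{Applications to cohomology}\label{sec:app}

\subsection{The Fourier--Mukai transform}
Define $L_M\in\Pic(J)$ by the formula for $\cL_M$, with $L_i$ in place of $\bL_i$. Then $\cL_M=\cO(\lambda)\otimes\pi^*L_M$.

\begin{lem}\label{lem:FM}
Let $M$ have dominant weight $\lambda$, and let $\cV$ be a vector bundle on $C^{(\lambda)}$. Suppose that $\cV\otimes\boxtimes_i\cO(d_i-j_i)$ has no higher cohomology on $|M|$ whenever $0\le j_i\le h^1(M_i)$. Then the $j$-th cohomology group of $R\Gamma(C^{(\lambda)},\cV\otimes L^{(\lambda)})^\vee\otimes L_M$ on $J$ is
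\[
\bigoplus_{\sum j_i=j}H^0\big(|M|,\cV\otimes\boxtimes_i\cO(d_i-j_i)\big)^\vee\otimes\bigotimes_i\wedge^{j_i}H^1(C,M_i).
\]
\end{lem}

\begin{proof}
By Serre duality on $J$, the dual of the complex to be computed is
\[
R\Gamma\big(J\times C^{(\lambda)},\ \cV\otimes L^{(\lambda)}\otimes L_M^{-1}\big)[\dim J].
\]
Take $(\cO(d_ic))_i$ as the origin of $J$, and put $\mathcal N=(\cO(d_ic))_i^{(\lambda)}$. This line bundle restricts to $\boxtimes_i\cO(d_i)$ on $|M|$. Using the autoduality of the Jacobian, define $a\colon C^{(\lambda)}\to\widehat J$ by $a(D)=(\cO(D_i)\otimes M_i^{-1})_i$. By the see-saw principle, $L^{(\lambda)}\otimes L_M^{-1}$ is $\mathcal N$ tensored with the pullback of the Poincar\'e bundle of $J\times\widehat J$. The derived direct image of that bundle on $\widehat J$ is $\cO_0[-\dim J]$; see \cite[\S13]{Mum}. So the displayed complex equals
\[
R\Gamma\big(C^{(\lambda)},\ \cV\otimes\mathcal N\otimes La^*\cO_0\big).
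\]

Near $M_i$, represent the cohomology of the Poincar\'e bundle by a minimal two-term complex. This exhibits $\mathrm{Sym}^{\lambda_i}C$ as the zero scheme in $|M_i|\times\Pic^{\lambda_i}(C)$ of a section of $H^1(M_i)\otimes\cO(1)$. The section vanishes identically over $M_i$, and it is regular by Riemann--Roch. Its Koszul complex gives
\[
\cH^{-j}(La^*\cO_0)=\bigoplus_{\sum j_i=j}\boxtimes_i\Big(\wedge^{j_i}H^1(M_i)^\vee\otimes\cO_{|M_i|}(-j_i)\Big).
\]
By hypothesis, the hypercohomology spectral sequence has a single nonzero column. Dualizing gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BWB} and Corollary~\ref{cor:local}]
Restrict Theorem~\ref{thm:main} to the trivial $G$-bundle by derived base change. If $\lambda$ is not dominant, all groups vanish. Otherwise
\[
H^j_\vir(\Md,\cL_M)=H^j(J,\cE\otimes L_M).
\]
This identification is $G$-equivariant, because $\Phi$ is defined over $\Bun_G$. Now apply Lemma~\ref{lem:FM} with $\cV=\cW$. Its hypothesis is automatic when $|M|$ is empty or a point. In general it holds by Serre vanishing, since every $d_i$ is large when $d$ is large. For the corollary, a general point $p$ satisfies $h^0(\cO(kp))=1$ and $h^1(\cO(kp))=g-k$ for $0\le k\le g$.
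\end{proof}

\subsection{Proof of Theorem~\ref{thm:quot}}
For $d\gg0$, the scheme $\Quot_d$ has the expected dimension~\cite{BDW}. It is a fibre of a morphism between smooth stacks, so it agrees with the derived fibre. The case $r=1$ is therefore Theorem~\ref{thm:BWB}. Assume $r\ge2$, and put $\lambda=\nu+m\omega_r$.

Let $\cQ$ be Laumon's stack of pairs $S\subset F$, where $F$ is a vector bundle of rank $N$ and degree $0$. It is open in the stack of extensions of a coherent sheaf by $S$, so $\cQ\to\Bun_{\mathrm{GL}_r}$ is smooth. Let $\cQ'$ parametrize in addition a full flag $S_1\subset\dots\subset S_r=S$ of subsheaves of degrees $-d_i$. Then $\cQ'$ is a smooth model for $\mathrm{GL}_N$. The map $\cQ'\to\cQ$ is a flat base change of a smooth model for $\mathrm{GL}_r$.

Suppose first that $m\ge0$. The presentation in Section~\ref{sec:weyl} gives a map from the global Weyl module of $\mathfrak{gl}_r$ of weight $\nu$, tensored with $\Gamma^m(\wedge^r\C^r\otimes A)$, to that of $\mathfrak{gl}_N$ of weight $\lambda$. It is the identity on $A_\lambda$, and is equivariant for jets of the stabilizer of $\C^r$. It induces
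\[
\cW^{\nu}_S\boxtimes(\det S)^{(m)}\to\cW^\lambda_F
\]
on $\cQ\times C^{(\nu)}\times\mathrm{Sym}^mC$. This map is first defined where $S$ is a subbundle near the divisor, and then extends by Hartogs' theorem. As in the construction of $\Phi$, we obtain a morphism on $\Bun_{\mathrm{GL}_N}\times\Pic^d(C)\times C^{(\nu)}$:
\[
\Psi\colon R\Gamma\big(\mathrm{Sym}^mC,\ \cW^\lambda_F\otimes L_r^{(m)}\big)^\vee\to R\pi_*\big((\cW^\nu_S)^\vee\otimes\cO(m\omega_r)\big).
\]
If $m<0$, we take the source of $\Psi$ to be zero.

We claim that $\Psi$ is an isomorphism for $d\gg0$. Let $L'=(L_1,\dots,L_{r-1})$ be line bundles of degrees $d_1,\dots,d_{r-1}$. Suppose that $(\nu,(d_i))$ for $\mathrm{GL}_r$ and $(\lambda,(d_i))$ for $\mathrm{GL}_N$ are both $(2g+|\lambda|)$-positive. Apply the functor
\[
R\Gamma\big(C^{(\nu)},\ -\otimes(L'^{(\nu)})^{-1}\otimes K_{C^{(\nu)}}\big)\big[|\nu|\big]
\]
to $\Psi$. By Serre duality and Theorem~\ref{thm:main} for $\mathrm{GL}_r$, the target becomes the direct image of $\cO(\lambda)$ from $\cQ'$, restricted to $L'$. For $m\ge0$ the morphism becomes $\Phi$, since highest weight sections compose. By Theorem~\ref{thm:main} for $\mathrm{GL}_N$, the functor therefore kills the cone of $\Psi$, for either sign of $m$.

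Choose $k$ so that $\cO(kc)^{(\nu)}$ is very ample. For $d\gg0$ there is a lift $\tilde d$ with all $(\tilde d,\alpha_i^\vee)$ as large as we wish. We can then choose $L'$ so that both positivity conditions hold for each of $L',L'(kc),\dots,L'(|\nu|kc)$. On a smooth projective variety of dimension $|\nu|$, any $|\nu|+1$ consecutive powers of a very ample bundle generate the derived category \cite[Theorem~4]{Orl}. So the cone of $\Psi$ vanishes, which proves the claim.

Finally, restrict $\Psi$ to the trivial bundle and to $D$. Lemma~\ref{lem:FM}, applied to $\cV=\cW|_{\{D\}\times\mathrm{Sym}^mC}$, gives the theorem. \qed

\begin{thebibliography}{99}

\bibitem{Amb} F.~Ambro, \emph{Quasi-log varieties}, Proc. Steklov Inst. Math. \textbf{240} (2003).

\bibitem{BDW} A.~Bertram, G.~Daskalopoulos and R.~Wentworth, \emph{Gromov invariants for holomorphic maps from Riemann surfaces to Grassmannians}, J. Amer. Math. Soc. \textbf{9} (1996).

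\bibitem{Bhatt} B.~Bhatt, \emph{Derived splinters in positive characteristic}, Compos. Math. \textbf{148} (2012).

\bibitem{BF1} A.~Braverman and M.~Finkelberg, \emph{Semi-infinite Schubert varieties and quantum $K$-theory of flag manifolds}, J. Amer. Math. Soc. \textbf{27} (2014).

\bibitem{BF2} A.~Braverman and M.~Finkelberg, \emph{Weyl modules and $q$-Whittaker functions}, Math. Ann. \textbf{359} (2014).

\bibitem{BG} A.~Braverman and D.~Gaitsgory, \emph{Geometric Eisenstein series}, Invent. Math. \textbf{150} (2002).

\bibitem{Cam} J.~Campbell, \emph{A resolution of singularities for Drinfeld's compactification by stable maps}, J. Algebraic Geom. \textbf{28} (2019); arXiv:1606.01518.

\bibitem{CFK} V.~Chari, G.~Fourier and T.~Khandai, \emph{A categorical approach to Weyl modules}, Transform. Groups \textbf{15} (2010).

\bibitem{CL} V.~Chari and S.~Loktev, \emph{Weyl, Demazure and fusion modules for the current algebra of $\mathfrak{sl}_{r+1}$}, Adv. Math. \textbf{207} (2006).

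\bibitem{DFF} I.~Dumanski, E.~Feigin and M.~Finkelberg, \emph{Beilinson--Drinfeld Schubert varieties and global Demazure modules}, arXiv:2003.12930.

\bibitem{FL} B.~Feigin and S.~Loktev, \emph{Multi-dimensional Weyl modules and symmetric functions}, Comm. Math. Phys. \textbf{251} (2004).

\bibitem{FoL} G.~Fourier and P.~Littelmann, \emph{Weyl modules, Demazure modules, KR-modules, crystals, fusion products and limit constructions}, Adv. Math. \textbf{211} (2007).

\bibitem{Fuj} O.~Fujino, \emph{Fundamental theorems for the log minimal model program}, Publ. Res. Inst. Math. Sci. \textbf{47} (2011).

\bibitem{GLS} A.~Gautam, F.~Lin and S.~Sinha, \emph{A Borel--Weil--Bott theorem for Quot schemes on $\bP^1$}, preprint.

\bibitem{Kato} S.~Kato, \emph{Frobenius splitting of Schubert varieties of semi-infinite flag manifolds}, Forum Math. Pi \textbf{9} (2021).

\bibitem{KNS} S.~Kato, S.~Naito and D.~Sagaki, \emph{Equivariant $K$-theory of semi-infinite flag manifolds and the Pieri--Chevalley formula}, Duke Math. J. \textbf{169} (2020).

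\bibitem{KP} B.~Kim and R.~Pandharipande, \emph{The connectedness of the moduli space of maps to homogeneous spaces}, in Symplectic geometry and mirror symmetry, World Scientific, 2001.

\bibitem{Kol} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013, Chapter~7.

\bibitem{Kov} S.~Kov\'acs, \emph{A characterization of rational singularities}, Duke Math. J. \textbf{102} (2000).

\bibitem{KS} S.~Kumar and K.~Schwede, \emph{Richardson varieties have Kawamata log terminal singularities}, Int. Math. Res. Not. (2014).

\bibitem{MN} A.~Marian and A.~Negu\c{t}, \emph{Derived categories of Quot schemes on smooth curves and tautological bundles}, preprint.

\bibitem{MOS} A.~Marian, D.~Oprea and S.~V.~Sam, \emph{On the cohomology of tautological bundles over Quot schemes of curves}, preprint.

\bibitem{MV} I.~Mirkovi\'c and K.~Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. \textbf{166} (2007).

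\bibitem{Mum} D.~Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

\bibitem{Naoi} K.~Naoi, \emph{Weyl modules, Demazure modules and finite crystals for non-simply laced type}, Adv. Math. \textbf{229} (2012).

\bibitem{Orl} D.~Orlov, \emph{Remarks on generators and dimensions of triangulated categories}, Mosc. Math. J. \textbf{9} (2009).

\bibitem{SZ} S.~Sinha and M.~Zhang, \emph{Quantum $K$-invariants via Quot schemes II}, arXiv preprint (2024).

\bibitem{Xu} K.~Xu, \emph{Moduli of bundles and semiorthogonal decomposition}, arXiv:2512.19948.

\end{thebibliography}

\end{document}
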